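\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\vr}{\varrho}
\newcommand{\ep}{\varepsilon}
\newcommand{\pt}{\partial_t}
\newcommand{\px}{\partial_x}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\lc}{{\rm lc}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\dx}{\,{\rm d}x}
\newcommand{\dt}{\,{\rm d}t}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

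\title{Uniqueness of admissible weak solutions to the isentropic Euler system in 1D ends at the classical lifespan}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\textbf{Abstract:} Bounded weak solutions of the one-dimensional isentropic Euler system which satisfy the energy inequality are unique as long as a Lipschitz solution exists. Very recently uniqueness was shown to fail for certain Riemann data. We prove that for a polytropic gas with $1<\gamma<3$ the weak--strong uniqueness principle has an exact converse. For all continuous periodic data without vacuum, and for all bounded periodic data of small oscillation, there is exactly one admissible weak solution up to the classical lifespan, and there are infinitely many on every longer time interval. We also prove, without any assumption of smallness or regularity, that a vacuum-free solution is never unique if it dissipates energy along a Lipschitz curve. In particular a vacuum-free BV solution is unique if and only if it is locally Lipschitz.

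\tableofcontents

\section{Introduction}

The subject of this paper is the isentropic Euler system in one space dimension,
\begin{equation}\label{eq:euler}
\begin{split}
\pt\vr+\px m&=0,\\
\pt m+\px\Big(\frac{m^2}{\vr}+\vr^\gamma\Big)&=0,
\end{split}
\end{equation}
for the density $\vr\ge0$ and the momentum $m=\vr u$. We write $U=(\vr,m)$. The position $x$ belongs to $\T=\R/\mathbb{Z}$, except in some auxiliary problems posed on $\R$. Throughout we assume
\[
1<\gamma<3,
\]
a range which contains the physical values $\gamma\le\frac53$ and the shallow water system $\gamma=2$.

We prescribe the initial values
\begin{equation}\label{eq:initial}
U(0,\cdot)=U^0
\end{equation}
and impose the energy inequality
\begin{equation}\label{eq:energy}
\pt\eta(U)+\px q(U)\le0,\qquad \eta=\frac{m^2}{2\vr}+\frac{\vr^\gamma}{\gamma-1},\quad q=(\eta+\vr^\gamma)\,u.
\end{equation}
An \emph{admissible weak solution} is a bounded distributional solution of \eqref{eq:euler}--\eqref{eq:energy}. The precise definition is given in Section \ref{s:main}.

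Such solutions exist globally in time for all bounded data \cite{DiP83,DCL,LPS}. Dafermos \cite{Daf79} and DiPerna \cite{DiP79} proved that a Lipschitz solution is the only admissible weak solution with its data. However, Lipschitz solutions usually break down in finite time \cite{Lax,CPZ}. Beyond that time uniqueness is known in smaller classes, described by bounds on the total variation or by trace conditions, see \cite{Bre,CKV,BMV,CFK}. This leaves a basic question: for which data, and for how long, does the energy inequality itself select one bounded solution?

In two space dimensions the answer is known for Riemann data which produce a shock. Building on the convex integration method of De Lellis and Sz\'ekelyhidi \cite{DLS1,DLS2} and on the vortex sheet example of Sz\'ekelyhidi \cite{Sz}, Chiodaroli, De Lellis and Kreml \cite{CDK} obtained infinitely many admissible solutions from a piecewise constant \emph{fan subsolution}. This was extended to all Riemann data with a shock in \cite{KM}, and to the full Euler system in \cite{AKKMM,KKMM}. These solutions depend on both space variables in an essential way.

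The one-dimensional problem is much more rigid. Kirchheim, M\"uller and \v Sver\'ak \cite{KMS} formulated it as a differential inclusion, and for a long time only obstructions to convex integration were found. Chen, Vasseur and Yu \cite{CVY} constructed non-unique solutions of other $2\times2$ systems without an entropy inequality. Krupa \cite{Kr} obtained non-unique admissible solutions for a specially designed pressure law which is not genuinely nonlinear. The work closest to ours is that of Lorent and Peng \cite{LP}. For a class of pressure laws including the polytropic ones, they showed that the local rank-one convex hull has interior points, and deduced that certain small Riemann data have infinitely many admissible solutions.

Here we pass from particular examples to a classification. For all continuous data without vacuum, and for all bounded data of small oscillation, we show that the admissible weak solution is unique on $(0,T)$ \emph{if and only if} a classical solution exists on $(0,T)$. In particular every non-constant datum of this kind has infinitely many global admissible weak solutions. We also show that no vacuum-free solution with a shock is unique. Here the shock may have any strength, and the surrounding flow need only be bounded.

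The proof has three parts. First, starting from the local splitting of Lorent and Peng, we show that convex integration is possible in a large explicit set of states, with no restriction on the energy flux. Second, we show how to start convex integration from a subsolution which is merely measurable. Since the set of states is not convex, mollification is not available, and we use thin and fast pressure pulses in its place. A subsolution is then obtained by adding a small fan whose cost is covered by the strict inequality at a shock, a device used for the two-dimensional Riemann problem in \cite{AKKMM}. Third, we show that a solution which avoids this construction is Lipschitz.

Section \ref{s:1D} collects the known facts that we use, and Section \ref{s:main} contains the statements. In Section \ref{s:exis} we prove that one subsolution yields infinitely many solutions. The theorems on shocks are proved in Section \ref{s:shock} and the classification in Section \ref{s:class}.

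\section{The classical 1D theory}\label{s:1D}

We use the constants
\[
\kappa=\frac{\gamma-1}{2},\qquad \lambda=\frac{3-\gamma}{2(\gamma-1)},\qquad \theta=1-\frac1\gamma,
\]
the sound speed $c=\sqrt\gamma\,\vr^\kappa$ and the Riemann invariants $w_\pm=u\pm c/\kappa$. The set $\Sigma_L$, consisting of the vacuum $U=0$ and the states with $-L\le w_-<w_+\le L$, is compact and convex. An entropy is called \emph{weak} if it vanishes at the vacuum.

\begin{propo}[\cite{DiP83,DCL,LPT,LPS}]\label{p:LPS}
For all data with values in $\Sigma_L$ there is a global admissible weak solution with values in $\Sigma_L$ which satisfies the entropy inequality, including the initial term, for every convex weak entropy. A sequence of $\Sigma_L$-valued weak solutions which satisfy these inequalities in an open set is precompact in $L^1_{\rm loc}$ of that set.
\end{propo}

An admissible weak solution on $(0,t_1)$ has a weak limit $U(t_1)$ as $t\uparrow t_1$. By convexity, the weak trace at $t_1$ of any convex entropy which satisfies its inequality is at least the value of that entropy at $U(t_1)$. Hence we may \emph{concatenate} $U$ with any admissible weak solution with data $U(t_1)$. In particular every admissible weak solution extends to all times.

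A function $U$ is \emph{$\delta$-close} to a constant state $\bar U$ with $\bar\vr>0$ if $|w_\pm-\bar w_\pm|\le\delta\bar c$ almost everywhere.

\begin{propo}[Glimm and Lax \cite{GL}, see also \cite{BCM}]\label{p:GL}
There are $\delta_\gamma,C>0$ with the following property. If data on $\R$ are $\delta$-close to a constant state and $\delta\le\delta_\gamma$, then they have an admissible weak solution in $BV_{\rm loc}((0,\infty)\times\R)$ which is $C\sqrt\delta$-close to that state.
\end{propo}

The constants do not depend on the state, by scaling and Galilean invariance. We fix $\delta_\gamma$ so small that these data and solutions satisfy $\sup w_-<\inf w_+$.

\begin{propo}[\cite{Smo}]\label{p:Riemann}
Consider Riemann data with positive densities for which $w_+$ or $w_-$ is strictly smaller on the right than on the left. Then the self-similar solution contains no vacuum and contains a shock, which dissipates energy at a constant positive rate.
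\end{propo}

The next computation is due to Lax \cite{Lax}, and the density bound to Chen, Pan and Zhu \cite{CPZ}. We include it because our solutions are only Lipschitz.

\begin{lemma}\label{l:Riccati}
Let $U$ be a locally Lipschitz solution with $\vr>0$ in an open set. Along almost every characteristic $x'=u\pm c$ the quantity $y_\pm=c^{-\lambda}\px w_\pm$ satisfies
\begin{equation}\label{eq:Riccati}
y_\pm'=-\tfrac{\gamma+1}{4}\,c^\lambda y_\pm^2 .
\end{equation}
Hence, as long as the characteristic exists on the time intervals shown,
\begin{equation}\label{eq:bounds}
-\Big(\int_t^{t+\tau}c^\lambda\Big)^{-1}\le\tfrac{\gamma+1}4\,y_\pm(t),\qquad
\tfrac{\gamma+1}4\,y_\pm(t)\le\Big(\int_{t-\tau}^{t}c^\lambda\Big)^{-1}.
\end{equation}
If the open set is $(0,T)\times\T$ and $U$ is bounded, then for each $t_0\in(0,T)$ there is $C$ with
\begin{equation}\label{eq:density}
\px w_\pm\le C,\qquad c^{-\lambda}\le C(1+t)\qquad\text{on }(t_0,T)\times\T.
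\end{equation}
\end{lemma}

\begin{proof}
Let $X(t,a)$ be the flow of $u+c$ starting at time $t_0$ and let $j=\partial_aX$. The flow is locally bi-Lipschitz, so the chain rule holds along almost every trajectory. We have $u+c=\frac{\gamma+1}4w_++\lambda\kappa w_-$. Along the flow $w_+$ is constant and $(\log c)'=-\kappa\,\px w_-$. Therefore
\[
(jc^\lambda)'=\tfrac{\gamma+1}4\,c^\lambda\,\px w_+(t_0,a),\qquad y_+=\px w_+(t_0,a)/(jc^\lambda),
\]
which gives \eqref{eq:Riccati} and \eqref{eq:bounds}. The other family is symmetric. On $\T$ we conclude that $y_\pm\le C$ for $t>t_0$. Along particle paths we then have $(c^{-\lambda})'=\lambda\kappa c^{-\lambda}\px u\le C$.
\end{proof}

\begin{lemma}[Weak--strong uniqueness, \cite{Daf79,DiP79,CFL}]\label{l:WS}
Let $U,V$ be admissible weak solutions with values in $\Sigma_L$ whose data agree on the base of the trapezoid $\Delta=\{0<t<\tau,\ |x-x_0|<r-\sigma t\}$. Suppose that in $\Delta$ the solution $V$ is locally Lipschitz, $\vr_V\ge\vr_*>0$ and $\px u_V\ge-C$. Then $U=V$ in $\Delta$, provided that $\sigma\ge\sigma_0(L,\vr_*)$. The same holds with $\Delta$ replaced by $(0,\tau)\times\T$.
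\end{lemma}

\begin{proof}
Put $\pi=\vr^\gamma-\vr_V^\gamma-\gamma\vr_V^{\gamma-1}(\vr-\vr_V)\ge0$. The relative energy is $\eta(U|V)=\frac12\vr(u-u_V)^2+\pi/(\gamma-1)$. Its flux is bounded by $\sigma_0\,\eta(U|V)$, and its production is at most $-\px u_V\,(\vr(u-u_V)^2+\pi)\le2C\eta(U|V)$. Both solutions attain their data strongly, by the energy inequality and the strict convexity of $\eta$. Gronwall's lemma finishes the proof.
\end{proof}

\section{Main results}\label{s:main}

All data below satisfy $0\le\vr^0\le C$ and $|m^0|\le C\vr^0$. The functions $m^2/\vr$, $\eta$ and $q$ are set to zero at the vacuum.

\begin{definition}
A pair $U=(\vr,m)$ with $0\le\vr\le C$ and $|m|\le C\vr$ is an \emph{admissible weak solution} on $(0,T)$ with data $U^0$ if
\begin{align*}
\iint\Big(U\,\pt\varphi+\big(m,\tfrac{m^2}{\vr}+\vr^\gamma\big)\px\varphi\Big)\dx\dt+\int U^0\varphi(0,\cdot)\dx&=0,\\
\iint\Big(\eta(U)\,\pt\varphi+q(U)\,\px\varphi\Big)\dx\dt+\int\eta(U^0)\varphi(0,\cdot)\dx&\ge0
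\end{align*}
for all $0\le\varphi\in C_c^\infty([0,T)\times\T)$. Its \emph{dissipation} is the non-negative measure $\mu=-\pt\eta(U)-\px q(U)$ on $(0,T)\times\T$. Solutions on $\R$ are defined in the same way.
\end{definition}

\begin{definition}
An admissible weak solution is \emph{vacuum-free} if $\inf\vr>0$ on $(0,T')\times\T$ for every $T'<T$. It is \emph{classical} if it is vacuum-free and locally Lipschitz on $(0,T)\times\T$. The \emph{classical lifespan} $T_*\in[0,\infty]$ of $U^0$ is the supremum of all $T$ for which a classical solution exists on $(0,T)$, with $T_*=0$ if there is none.
\end{definition}

\begin{definition}
Data $U^0$ have \emph{small local oscillation} if every point of $\T$ has a neighborhood on which $U^0$ is $\delta_\gamma$-close to some constant state.
\end{definition}

This class contains all continuous data with positive density, of any size, as well as all measurable data which are uniformly close to a constant. Our principal result is the following.

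\begin{theorem}\label{t:class}
Let $U^0$ have small local oscillation.
\begin{itemize}
\item[(i)] If $0<T\le T_*$, there is exactly one admissible weak solution on $(0,T)$, and it is classical.
\item[(ii)] If $T>T_*$, there are infinitely many admissible weak solutions on $(0,T)$.
\item[(iii)] We have $T_*>0$ if and only if $\px w^0_\pm\ge-C$ in the sense of distributions for some $C$. We have $T_*=\infty$ if and only if $U^0$ is constant.
\end{itemize}
\end{theorem}

The next two theorems require no smallness.

\begin{theorem}\label{t:shock}
Let $U$ be an admissible weak solution on $(0,T)$, and let $\Gamma=\{x=y(t)\}$ be a compact Lipschitz graph in $(0,T)\times\T$ near which the density is bounded below. If $\mu(\Gamma)>0$, then there are infinitely many admissible weak solutions on $(0,T)$ with the same data as $U$.
\end{theorem}

\begin{theorem}\label{t:jump}
Suppose that at some point $U^0$ has one-sided limits with positive densities, and that $w^0_+$ or $w_-^0$ jumps downwards there. Then for every $T>0$ there are infinitely many admissible weak solutions on $(0,T)$.
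\end{theorem}

\begin{corollary}\label{c:BV}
Let $U$ be a vacuum-free admissible weak solution on $(0,T)$ which is continuous on $(0,T)\times\T$ or belongs to $BV_{\rm loc}((0,T)\times\T)$. If $U$ is locally Lipschitz, it is the only admissible weak solution with its data. Otherwise there are infinitely many.
\end{corollary}

\begin{remark}
Uniqueness is thus lost immediately for continuous data whose Riemann invariants are not one-sided Lipschitz, and at the first singularity for smooth data. Since Lemma \ref{l:WS} also holds on $\T^d$, the same classification is valid for planar data in every dimension.
\end{remark}

\begin{remark}
Admissibility refers to the single inequality \eqref{eq:energy}, and we make no claim about solutions satisfying all entropy inequalities. We also do not decide whether Theorem \ref{t:class} extends to bounded data which have large oscillation at arbitrarily small scales. The oscillating part of our solutions stays away from the vacuum, but their continuation by Proposition \ref{p:LPS} is not known to do so.
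\end{remark}

\section{Existence of infinitely many admissible weak solutions}\label{s:exis}

We regard \eqref{eq:euler}, \eqref{eq:energy} as the linear system
\begin{equation}\label{eq:linear}
\pt\vr+\px m=0,\qquad \pt m+\px\Pi=0,\qquad \pt E+\px F\le0
\end{equation}
for $Z=(\vr,m,\Pi,E,F)$, together with the constraint
\[
Z=Z(U):=\Big(\vr,m,\frac{m^2}\vr+\vr^\gamma,\eta(U),q(U)\Big).
\]
Let $K=\{Z(U):\vr>0\}$. With $P=\Pi-m^2/\vr$ we introduce the open set
\begin{equation}\label{eq:O}
\cO=\Big\{Z:\ \vr>0,\ P>0,\ \ \lambda\vr^\gamma<E-\tfrac12\Pi<\lambda\vr P^\theta\Big\}.
\end{equation}
It puts no restriction on $F$. It is disjoint from $K$, where both of the last inequalities become equalities.

\begin{definition}
Let $\Omega$ be a non-empty bounded open subset of $(0,T)\times\T$ or $(0,T)\times\R$. An \emph{admissible subsolution} with \emph{wild set} $\Omega$ and data $U^0$ is a bounded weak solution $Z$ of \eqref{eq:linear}, with initial values $(\vr^0,m^0,\eta(U^0))$ for $(\vr,m,E)$, such that
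\begin{enumerate}
\item outside $\Omega$ we have $Z=Z(\vr,m)$, $\vr\ge0$ and $|m|\le C\vr$ almost everywhere;
\item on $\Omega$ the values of $Z$ lie in a compact subset of $\cO$.
\end{enumerate}
No continuity is required.
\end{definition}

\subsection{Sufficient condition for non-uniqueness}

\begin{theorem}\label{t:cond}
If there is an admissible subsolution $Z$ with wild set $\Omega$, then there are admissible weak solutions with the same data which agree with $(\vr,m)$ outside $\Omega$, and whose restrictions to any non-empty open subset of $\Omega$ form an infinite set. On $\Omega$ their values lie in one compact subset of $\{\vr>0\}$.
\end{theorem}

We perturb $Z$ by fields of the form
\[
\cL(\phi,\psi)=(\phi_{xx},-\phi_{tx},\phi_{tt},\psi_x,-\psi_t),
\]
which solve \eqref{eq:linear} with equality. The corresponding wave cone is
\[
\Lambda=\big\{(a\nu_x^2,-a\nu_t\nu_x,a\nu_t^2,b\nu_x,-b\nu_t):\ a,b\in\R,\ \nu\in\R^2\big\}.
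\]
It contains all vectors $(a,\sigma a,\sigma^2a,b,\sigma b)$ and the plane $\{0\}^3\times\R^2$. A segment is a $\Lambda$-segment if its direction lies in $\Lambda$. The \emph{lamination hull} $\cA^\lc$ consists of the points obtained from $\cA$ by adding $\Lambda$-segments finitely many times. It is open if $\cA$ is open.

Let $K_\ep$ be the open $\ep$-neighborhood of $K$. An open set $\cU$ with compact closure in $\{\vr>0\}$ is called \emph{reducible} if
\[
\cU=(\cU\cap K_\ep)^\lc\qquad\text{for every }\ep>0.
\]
This is a form of the in-approximations of \cite{MS}. Theorem \ref{t:cond} rests on two propositions, proved in Sections \ref{ss:alg} and \ref{ss:cont}.

\begin{propo}\label{p:hull}
Every compact subset of $\cO$ is contained in a reducible set.
\end{propo}

\begin{propo}\label{p:cont}
Every admissible subsolution can be changed on its wild set $\Omega$ into an admissible subsolution, with the same data and wild set, which is continuous on an open subset of $\Omega$ of full measure.
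\end{propo}

\begin{proof}[Proof of Theorem \ref{t:cond}]
By the two propositions we may assume that $Z$ is continuous on an open set $\Omega'\subset\Omega$ of full measure and takes values there in a reducible set $\cU$. We use the Baire argument, as in \cite{DLS1}. Let $X_0$ be the set of all $Z+\cL(\phi,\psi)$ with $\phi,\psi\in C_c^\infty(\Omega')$ which map $\Omega'$ into $\cU$, and let $X$ be its weak$^*$ closure. Then $X$ is compact and metrizable. Its elements solve \eqref{eq:linear} with the given data, equal $Z$ outside $\Omega$, and map $\Omega$ into the closed convex hull of $\cU$.

Let $A$ lie on a $\Lambda$-segment $[A_0,A_1]$ and let $\mathcal Q$ be a square. Consider the plane waves
\[
\phi=aN^{-2}\zeta\,f(N\nu\cdot(t,x)),\qquad \psi=bN^{-1}\zeta\,f'(N\nu\cdot(t,x)),
\]
with a cut-off $\zeta\in C_c^\infty(\mathcal Q)$, a periodic $f$ such that $f''$ is a smoothed two-valued function, and $N$ large. They give $A+\cL(\phi,\psi)$ arbitrarily close to the segment, and equal to $A_0$ or $A_1$ on open sets which almost fill $\mathcal Q$. By induction on the number of splittings, for every $A\in\cU$ and $\ep>0$ there are $\phi,\psi\in C_c^\infty(\mathcal Q)$ with
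\[
A+\cL(\phi,\psi)\in\cU\ \text{ in }\mathcal Q,\qquad \int_{\mathcal Q}\dist(A+\cL(\phi,\psi),K)<\ep|\mathcal Q|.
\]
The same $\phi,\psi$ work for all values near $A$. Given $W\in X_0$, we fill most of $\Omega'$ with small squares and insert rescaled copies of finitely many such perturbations. These have mean zero, so $W$ is a weak$^*$ limit of $W_n\in X_0$ with $\int_\Omega\dist(W_n,K)\to0$. By a diagonal argument the same is true for every $W\in X$.

The identity map from $X$ to $L^2(\Omega)$ is a pointwise limit of mollifications, so its points of continuity are dense. At such a point $W_n\to W$ strongly, hence $W\in K$ almost everywhere in $\Omega$, and $W$ is an admissible weak solution. If these solutions had only finitely many restrictions to some open subset of $\Omega$, then by density one of them would agree there with $Z$. This is impossible because $\cO\cap K=\emptyset$.
\end{proof}

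\subsection{Algebraic equations and inequalities}\label{ss:alg}

In this subsection we prove Proposition \ref{p:hull}. On $\{\vr>0\}$ we use the Lagrangian quantities (compare \cite{Wag})
\[
v=\frac1\vr,\quad u=\frac m\vr,\quad P=\Pi-\frac{m^2}\vr,\quad H=\frac E\vr,\quad Q=F-uE,
\]
and
\[
G=H-\tfrac12u^2-\tfrac12vP=\frac{E-\frac12\Pi}{\vr},\qquad J=Q-uP.
\]
Then $(v,u,P,G,J)$ are coordinates. With $p(v)=v^{-\gamma}$ and $k(v)=\lambda v^{1-\gamma}$, the set $K$ is given by $P=p(v)$, $G=k(v)$, $J=0$. The set $\cO$ is given by $(v,P,G)\in\cO_0$, where
\[
\cO_0=\{v>0,\ P>0,\ k(v)<G<\lambda P^\theta\}
\]
is convex. A \emph{slice} is a plane on which $(v,u,P)$ is fixed. All its directions belong to $\Lambda$, and $(G,J)$ are affine coordinates on it.

For two points we write $[v]=v_1-v_0$ and $\bar v=\frac12(v_0+v_1)$, and similarly for the other variables. We set
\begin{equation}\label{eq:M}
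M=[G]+\tfrac32\bar P[v]+\tfrac12\bar v[P].
\end{equation}

\begin{lemma}\label{l:segment}
Suppose that $[v]\ne0$ and that, for some $s\in\R$,
\[
[u]=-s[v],\qquad [P]=-s^2[v],\qquad [J]=sM.
\]
Then the two points are joined by a $\Lambda$-segment. It has a parametrization by $\tau\in[0,1]$ in which $v,u,P,G$ are affine and
\begin{equation}\label{eq:J}
J(\tau)=(1-\tau)J_0+\tau J_1+s^3[v]^2\,\tau(1-\tau).
\end{equation}
\end{lemma}

\begin{proof}
Expanding the products gives $[Q]-s[H]=[J]-sM=0$. The number $\sigma=u+sv$ is the same at both points, and so are
\[
m-\sigma\vr=-s,\qquad \Pi-\sigma m=P-su,\qquad F-\sigma E=Q-sH .
\]
Hence the difference of the points lies in $\Lambda$, and these three quantities are constant on the segment. The projective map $(\vr,E)\mapsto(v,H)$ preserves segments, so $v,u,P,H,Q$ are affine in a common parameter $\tau$. Since $[u]^2+[v][P]=0$, so is $G$. Finally, $[u][P]=s^3[v]^2$ gives \eqref{eq:J}.
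\end{proof}

Let $\cH$ be the union of all reducible sets. If $\cU_1,\cU_2$ are reducible, so is $(\cU_1\cup\cU_2)^\lc$. Hence $\cH$ is open and equal to its lamination hull, and each of its compact subsets lies in one reducible set. We must show that $\cO\subset\cH$.

Galilean transformations, the reflection $(u,J)\mapsto(-u,-J)$ and the scaling of \eqref{eq:euler} act linearly on $Z$ and preserve $K$ and $\Lambda$. Thus they preserve $\cH$. Consequently membership in $\cH$ does not depend on $u$, and the slices of $\cH$ are convex and symmetric in $J$. The scaling multiplies $(v,P,G)$ by $(\alpha^{-1},\alpha^\gamma,\alpha^{\gamma-1})$ and leaves $Pv^\gamma$ unchanged.

\subsubsection{Points near $K$}

Put $\beta=\frac{3-\gamma}{2(\gamma+1)}$, so that $k''(v)=\beta v\,p''(v)$, and let
\[
\delta=P-p(v),\qquad g=G-k(v)-\beta v\delta.
\]
A \emph{center} is a point with $\delta>0$ and $g=J=0$. Since $0<\beta<\lambda\theta$, centers with small $\delta v^\gamma$ belong to $\cO$. The next lemma is a version of the splitting found by Lorent and Peng \cite[Theorem 4.4]{LP}.

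\begin{lemma}\label{l:local}
All centers with sufficiently small $\delta v^\gamma$ belong to $\cH$.
\end{lemma}

\begin{proof}
Fix $v\in[\frac12,2]$, $u\in\R$ and $\ell\in\{\frac12,2\}$. For small $a>0$ consider two centers with $v_0=v-a$, $v_1=v+\ell a$ and with $\delta$ equal to $\ep_0$ and $\ep_1=a^3$ respectively. For them
\[
M=\Big(\bar p\,[v]-\int_{v_0}^{v_1}p\Big)+\big((\beta+\tfrac12)v+O(a)\big)\ep_1-\big((\beta+\tfrac12)v+O(a)\big)\ep_0,
\]
where $\bar p=\frac12(p(v_0)+p(v_1))$. The first bracket is positive and $O(a^3)$. So $M=0$ determines a positive $\ep_0=O(a^3)$ which is continuous in $a$. By Lemma \ref{l:segment} the centers are joined by a $\Lambda$-segment for either sign of $s$, where $s^2=-p'(v)+O(a)$. We choose their velocities so that the segment passes through the given $(v,u)$.

Linear interpolation of a function $h$ between $v_0$ and $v_1$ exceeds $h(v)$ by
\[
\tfrac12h''(v)\,\ell a^2+\tfrac16h'''(v)\,\ell(\ell-1)a^3+O(a^4).
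\]
We apply this to $p$ and to $k-\beta vp$ with the factor $v$ frozen. The latter function has second derivative $0$ and third derivative $k''(v)/v>0$ at $v$. Thus at the point of the segment above $(v,u)$,
\[
\delta=\tfrac12p''(v)\,\ell a^2+O(a^3),\qquad g=\frac{k''(v)}{6v}\,\ell(\ell-1)a^3+O(a^4),\qquad J=s^3\ell a^2.
\]
By continuity every small value of $\delta$ is attained, with $a$ comparable to $\delta^{1/2}$. The two values of $\ell$ and the two signs of $s$ give four points in the same slice, whose convex hull contains a rectangle
\begin{equation}\label{eq:rect}
|g|<c_0\delta^{3/2},\qquad |J|<c_0\delta .
\end{equation}
Hence for $\delta<\delta_0$ every point satisfying \eqref{eq:rect} lies in the lamination hull of centers with
\[
\delta'\le\delta/4,\qquad |v'-v|+|u'-u|\le C_0\delta^{1/2}.
\]
Let $\cA$ be the open set defined by \eqref{eq:rect}, $0<\delta<\delta_0$ and $|v-1|+|u|+2C_0\delta^{1/2}<\frac12$. If the original point lies in $\cA$, so do the new centers. Iterating, we find $\cA\subset(\cA\cap K_\ep)^\lc$ for every $\ep>0$. So $\cA^\lc$ is reducible, and the lemma follows by the symmetries.
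\end{proof}

\subsubsection{Points far from $K$}

Let $\cD$ be the set of $(v,P,G)\in\cO_0$ above which there is a point of $\cH$. By symmetry and convexity of the slices, the point with $J=0$ then belongs to $\cH$. If two points of $\cD$ satisfy $[v][P]<0$ and $M=0$, the segment between them lies in $\cD$ by Lemma \ref{l:segment}.

Given $(1,P,G)\in\cD$, the value of \eqref{eq:M} between the point of $K$ with specific volume $V>1$ and this point is
\begin{equation}\label{eq:MV}
M(V)=G-k(V)-\tfrac34\big(P+p(V)\big)(V-1)+\tfrac14(V+1)\big(P-p(V)\big).
\end{equation}
If $M$ changes sign on a compact interval, it still does so after the point of $K$ is replaced by a center with small $\delta$. By Lemma \ref{l:local} we then obtain a segment in $\cD$ which joins $(1,P,G)$ to a center with $V$ in that interval.

\begin{lemma}\label{l:cold}
The function $Pv^\gamma$ is unbounded on $\cD$.
\end{lemma}

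\begin{proof}
Suppose that its supremum $S>1$ is finite. We first evaluate \eqref{eq:MV} for $P=S$ and $G=k(1)$. Let $V_0=1+h$, $0<h<1/\gamma$, solve $p(V_0)=S(1-\gamma h)$. Since $k'=-\frac{3-\gamma}2p$, we have $k(1)-k(V_0)\ge\frac{3-\gamma}2h\,p(V_0)$, and so
\[
M(V_0)\ge\frac{Sh}2\Big((3-\gamma)(1-\gamma h)-(3-\gamma-2\gamma h)\Big)=\frac{Sh^2}{2}\gamma(\gamma-1)>0.
\]
Fix $V_1>V_0$ with $M(V_1)>0$. The slope of the chord from $(1,S)$ to $(V,p(V))$ increases strictly with $V$ and equals $-\gamma S$ for $V=V_0$. Hence the chord to $(V_1,p(V_1))$ contains a point where $Pv^\gamma>S$.

Now take $(1,P,G)\in\cD$ with $P$ close to $S$. Since $G>k(1)$, we still have $M(V_1)>0$, and the chord from $(1,P)$ to $(V_1,p(V_1))$ still contains such a point. Moreover $M(V)\to-\infty$ as $V\to\infty$. So $\cD$ contains a segment from $(1,P,G)$ to a center with $V>V_1$. Its projection to the $(v,P)$-plane lies above that chord, which contradicts the definition of $S$.
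\end{proof}

\begin{lemma}\label{l:flux}
If $(v,P,G)\in\cD$, then $(v,u,P,G,J)\in\cH$ for all $u$ and $J$.
\end{lemma}

\begin{proof}
Take $(1,P_n,G_n)\in\cD$ with $P_n\to\infty$. Since $G_n<\lambda P_n^\theta$, the corresponding functions \eqref{eq:MV} satisfy $M(V)/P_n\to1-V/2$ locally uniformly. Thus $\cH$ contains $\Lambda$-segments, with $J=0$ at both ends, from centers with $V_n\to2$ and $\delta_n\to0$ to these points. Their speeds satisfy $s_n^2/P_n\to1$.

Fix $S>1$ and let $\tau_n$ be a parameter, measured from the center, at which $Pv^\gamma=S$. At this point $v\to2$ and $s_n^2\tau_n\to2^{-\gamma}(S-1)$, so $|J|\to\infty$ by \eqref{eq:J}. Also $G$ stays bounded, because the segment lies above $\cO_0$. After rescaling, the slice of $\cH$ with $v=1$, $P=S$ contains points with bounded $G$ and $J\to\pm\infty$. An open convex set with this property is a union of lines parallel to the $J$-axis.
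\end{proof}

\begin{proof}[Proof of Proposition \ref{p:hull}]
By Lemma \ref{l:flux} it remains to prove that $\cD=\cO_0$. The same lemma lets us satisfy $[J]=sM$ by the choice of $J$. Hence any two points of $\cD$ with $[v][P]<0$ are joined by a segment in $\cD$.

Fix $(v,P)$ with $P>p(v)$. For $V>v$, the line through $(V,p(V))$ and $(v,P)$ meets the graph of $p$ again at some $V'<v$. Write $v=\tau V'+(1-\tau)V$ and put $G_V=\tau k(V')+(1-\tau)k(V)$. Applying this construction to $(v,P-\ep)$ and replacing the two ends by centers with $\delta=\ep$, we see that $G_V$ lies in the closure of the interval $\{G:(v,P,G)\in\cD\}$.

As $V\downarrow v$ we have $V'\to0$, $\tau\to0$ and $\tau k(V')=\lambda V'\tau p(V')\le\lambda V'P\to0$. Thus $G_V\to k(v)$. As $V\to\infty$ we have $V'\to P^{-1/\gamma}$ and $\tau\to1$, so $G_V\to\lambda P^\theta$. The interval is therefore $(k(v),\lambda P^\theta)$.
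\end{proof}

\subsection{Passing to continuous subsolutions}\label{ss:cont}

We now prove Proposition \ref{p:cont}. Near a Lebesgue point we would like to replace $Z$ by a constant by means of a cut-off. In the transition layer this produces convex combinations of states which may be far apart, and these need not lie in $\cO$. We therefore cover the layer by thin pulses which move the states into a convex part of $\cO$.

Let $\cC\subset\cO$ be a compact set containing the values of $Z$ on $\Omega$. Choose $d>0$ such that its closed $d$-neighborhood $\cC_d$ lies in $\cO$, and let $B$ be the convex hull of $\cC_d$. Put
\[
A_\pm=\big(\sigma^{-1},\pm1,\sigma,e,\pm\sigma e\big),\qquad e=\tfrac12\sigma+\sigma^{\theta/2}.
\]
On $B+A$, where $A\in\{A_+,A_-,A_++A_-\}$, the density is bounded above and below uniformly for large $\sigma$. There $P$ is comparable to $\sigma$, and $E-\frac12\Pi$ is comparable to $\sigma^{\theta/2}$. By \eqref{eq:O} we can fix $\sigma$ so large that
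\begin{equation}\label{eq:convex}
B+A\subset\cO\qquad\text{for }A\in\{A_+,A_-,A_++A_-\}.
\end{equation}

\subsubsection{Pulses}

Let $R=(-6,6)\times(-3\sigma,3\sigma)$. Fix $\chi\in C_c^\infty((-3\sigma,3\sigma);[0,1])$ equal to $1$ on $[-2\sigma,2\sigma]$, and $\zeta\in C_c^\infty((-6,6))$ equal to $1$ on $[-5,5]$. For $0<h<1$, a sign $\pm$ and $l\in\{-1,1\}$, put $\xi=t\mp x/\sigma-l$ and define the \emph{lens} $\mathcal N=\{0<\xi<h\chi(x)\}$. Let
\[
\Psi=\tfrac12\big(\xi_+^2-(\xi-h\chi)_+^2\big),\qquad \phi=\sigma\zeta(t)\Psi,\qquad \psi=\mp\sigma e\,\zeta(t)\Psi_t .
\]
On $R$ the function $\Psi$ and its first derivatives are $O(h)$, and
\[
(\Psi_{xx},-\Psi_{tx},\Psi_{tt})=(\sigma^{-2},\pm\sigma^{-1},1)\one_{\mathcal N}+O(h).
\]
Hence $\phi\in W^{2,\infty}$ and $\psi\in W^{1,\infty}$ have compact support in $R$, and
\begin{equation}\label{eq:pulse}
\cL(\phi,\psi)=A_\pm\one_{\mathcal N}+O(h)\qquad\text{uniformly}.
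\end{equation}
This field is continuous off the curves $\xi=0$ and $\xi=h\chi$. Let $W_h$ be the sum of the four fields so obtained.

Lenses with the same sign are disjoint. The boundary of the diamond $D=\{|t-h/2|+|x|/\sigma<1\}$ is contained in the union of the four lenses, and $|D|=|R|/36$. Choose $\omega\in C_c^\infty(R;[0,1])$ which equals $1$ on $D$ and is supported in the union of $D$ and the lenses.

\subsubsection{Modification near a Lebesgue point}

Let $O\subset\Omega$ be an open set on which $Z\in\cC_{d'}$, and let $0<\ep\le d-d'$. Fix $h$ so small that the total error in \eqref{eq:pulse} is below $\ep/2$. Consider a Lebesgue point in $O$ with value $Z^*$. We identify a dilate of $R$ by the factor $r$, centered at this point, with $R$. As $r\to0$ we have $Z\to Z^*$ in $L^3(R)$.

By the first two equations in \eqref{eq:linear} there is $\Phi\in W^{2,\infty}(R)$, vanishing to first order at the origin, with
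\[
(\vr-\vr^*,m-m^*,\Pi-\Pi^*)=(\Phi_{xx},-\Phi_{tx},\Phi_{tt}).
\]
By the Arzel\`a--Ascoli theorem $\Phi\to0$ in $C^1$. Next write $\pt E+\px F=-\mu\le0$ and put
\[
f=(E-E^*)\,\omega_t+(F-F^*)\,\omega_x .
\]
Then $f\to0$ in $L^3(R)$, and its mean value $\langle f\rangle=|R|^{-1}\int\omega\,{\rm d}\mu$ is non-negative. By Bogovski\u\i's theorem \cite{Bog} there is $b\in W_0^{1,3}(R;\R^2)$ with space-time divergence $f-\langle f\rangle$ and $\|b\|_{W^{1,3}}\le C\|f\|_{L^3}$. In particular $b$ is continuous and tends to zero uniformly. Define
\[
Z'=Z-\cL(\omega\Phi,0)+\Big(0,0,0,\ b-\omega\,(E-E^*,F-F^*)\Big)+W_h .
\]
This field agrees with $Z$ outside $R$ and solves \eqref{eq:linear}, because
\[
\pt E'+\px F'=-(1-\omega)\mu-\langle f\rangle\one_R\le0 .
\]
For all small $r$ it differs by at most $\ep$ from
\[
(1-\omega)Z+\omega Z^*+\sum A_\pm\one_{\mathcal N},
\]
where the sum is over the four lenses. It follows that, up to a closed null set, $R$ splits into open sets of three kinds:
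\begin{itemize}
\item[(a)] the diamond $D$, where $Z'$ is continuous and takes values in $\cC_d$ or in one of the sets \eqref{eq:convex};
\item[(b)] the parts of the lenses outside $D$, on each of which $Z'$ takes values in one of the sets \eqref{eq:convex};
\item[(c)] the rest, where $\omega=0$ and $Z'\in\cC_{d'+\ep}$.
\end{itemize}

\subsubsection{Exhaustion}

By Vitali's theorem, finitely many disjoint closed rectangles of this kind cover at least half of $O$. We modify $Z$ in all of them and set aside the pieces (a) and (b). Up to a null set there remains an open set of measure at most $\frac{71}{72}|O|$, on which the values lie in $\cC_{d'+\ep}$. We start with $O=\Omega$, $d'=0$ and repeat the procedure on the remainder, with $\ep=2^{-n}d$ in the $n$-th step. Almost every point is modified finitely often. So the fields converge boundedly almost everywhere, and the limit solves \eqref{eq:linear} with the same data.

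Up to a null set, $\Omega$ is now the union of an open set on which the limit is continuous and three open sets on which it takes values in the compact convex sets \eqref{eq:convex}. On each of the latter we run the same iteration without $W_h$. No pulses are needed there, since $(1-\omega)Z+\omega Z^*$ stays in the convex set. We choose the errors with a sum smaller than the distance of that set from the complement of $\cO$. This proves Proposition \ref{p:cont}. \qed

\section{Proof of Theorems \ref{t:shock} and \ref{t:jump}}\label{s:shock}

\subsection{Reduction to a local problem}

\begin{lemma}\label{l:glue}
Let $U^0$ be data on $\T$ and $0<r<\frac12$. Let $V$ be an admissible weak solution on $(0,\tau)\times\R$, with density bounded below, whose data agree with $U^0$ on $(-r,r)$. Then $U^0$ has a global admissible weak solution which equals $V$ on $(0,\tau')\times(-r/2,r/2)$. The time $\tau'>0$ depends only on $\tau$, $r$ and the bounds for $U^0$ and $V$.
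\end{lemma}

\begin{proof}
Let $\Sigma_L$ contain the values of $U^0$ and $V$, and let $\sigma_0$ be as in Lemma \ref{l:WS}. Put $\sigma=2\sigma_0$ and $\tau'=\min\{\tau/2,r/(4\sigma)\}$. For almost every $r'\in(3r/4,r)$, the weak formulation for $V$ holds on the trapezoid
\[
\Delta=\{0<t<\tau',\ |x|<r'-\sigma t\},
\]
with boundary terms on the slanted sides given by the values of $V$. Fix such an $r'$.

Let $t_n=n\tau'/N$, and let $b_n^\pm$ be the averages of $V$ over the right and left sides between $t_n$ and $t_{n+1}$. We define $U^N$ outside $\Delta$ step by step. At time $t_n$ we take the state already constructed outside $\Delta$, which is $U^0$ for $n=0$. We fill the right and left halves of the section of $\Delta$ with $b_n^+$ and $b_n^-$, and solve up to $t_{n+1}$ by Proposition \ref{p:LPS}. By Lemma \ref{l:WS}, applied to constant solutions, the result equals $b_n^\pm$ near the two sides for $t_n<t<t_{n+1}$.

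Thus, outside $\Delta$, the function $U^N$ is a solution with data $U^0$ and boundary values $b_n^\pm$, and it satisfies all the inequalities of Proposition \ref{p:LPS}. A subsequence converges almost everywhere, while the boundary values converge in $L^1$ to those of $V$. We define the solution to be the limit outside $\Delta$ and $V$ inside. The boundary terms cancel in the equations and in the energy inequality. Finally we extend the solution past $\tau'$ by concatenation.
\end{proof}

\subsection{A fan fed by a shock}

\begin{lemma}\label{l:fan}
Let $\mathcal K$ be a compact set of states with positive density, $y$ a Lipschitz function with $y(0)=0$, and $D_0>0$. Let $I\subset(0,\infty)$ be measurable with $|I\cap(0,t)|/t\to1$ as $t\to0$. For every sufficiently large $\sigma$ there are $\tau,\delta>0$ and a bounded field $W$ on $(0,\tau)\times\R$ with the following properties.
\begin{enumerate}
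\item $W$ vanishes outside the cone $\Omega=\{0<t<\tau,\ |x|<\sigma t\}$.
\item $W$ solves the first two equations of \eqref{eq:linear}, and $\pt W_E+\px W_F\le D_0\one_I(t)\,\delta_{x=y(t)}$.
\item For $(t,x)\in\Omega$ and $\dist(Z,Z(\mathcal K))\le\delta$, the points $Z+W(t,x)$ lie in one compact subset of $\cO$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma$ exceed both $1$ and the Lipschitz constant of $y$. The function
\[
\phi=\tfrac12\big(t-|x|/\sigma\big)_+^2-\tfrac14\big(t-2|x|/\sigma\big)_+^2
\]
is $C^{1,1}$, also across $x=0$, and vanishes for $|x|\ge\sigma t$. Its second derivatives are piecewise constant. In the cone $\phi_{tt}\in\{\frac12,1\}$ and $|\phi_{xx}|,|\phi_{tx}|\le1/\sigma$. Moreover $\int\phi_{tt}\dx=\frac32\sigma t$. Put
\[
\alpha_0=\tfrac12(1+\lambda\theta),\qquad \alpha(t)=\alpha_0\,\frac{|I\cap(0,t)|}{t},\qquad \Psi(t,x)=\alpha(t)\int_{-\infty}^x\phi_{tt}(t,x')\dx' .
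\]
We have $\Psi=t\alpha(t)\Psi_0(x/t)$, where $\Psi_0$ is Lipschitz and constant on each side of $[-\sigma,\sigma]$. So $\Psi$ is Lipschitz. To the right of the cone $\Psi_t=\frac32\sigma\alpha_0\one_I$. Define
\[
W=\ep\Big(\phi_{xx},\,-\phi_{tx},\,\phi_{tt},\,\Psi_x,\,-\Psi_t+\tfrac32\sigma\alpha_0\one_I(t)\one_{x>y(t)}\Big).
\]
Property 1 holds, and so does property 2 if $\frac32\ep\sigma\alpha_0\le D_0$.

Choose $\tau$ so that $\alpha(t)-\frac12\in[\frac14\lambda\theta,\frac12\lambda\theta]$ for $t<\tau$. For $U\in\mathcal K$ and $(t,x)\in\Omega$, Taylor expansion at the point $Z(U)+W$ gives
\begin{align*}
E-\tfrac12\Pi-\lambda\vr^\gamma&=\ep\phi_{tt}\big(\alpha-\tfrac12\big)+O(\ep/\sigma),\\
\lambda\vr P^\theta-\big(E-\tfrac12\Pi\big)&=\ep\phi_{tt}\big(\lambda\theta-\alpha+\tfrac12\big)+O(\ep/\sigma+\ep^2),
\end{align*}
with constants depending only on $\mathcal K$. For large $\sigma$ and small $\ep$ both expressions are at least $\ep\lambda\theta/16$. Since $W_F$ is bounded and $\cO$ does not restrict $F$, property 3 holds for small $\delta$.
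\end{proof}

Because $W$ is bounded and its support shrinks to a point, property 2 remains valid when $W$ is extended by zero to $t\le0$.

\subsection{Proof of Theorem \ref{t:shock}}

The measure $\mu$ is the divergence of a bounded field, so a ball of radius $r$ has measure at most $Cr$. Hence the restriction of $\mu$ to $\Gamma$ is absolutely continuous with respect to ${\rm d}t$. As $\mu(\Gamma)>0$, there are $D_0>0$ and a set $I$ of positive measure with
\[
\mu\ge D_0\one_I(t)\,\delta_{x=y(t)}.
\]
Let $t_0$ be a density point of $I$, and let $\mathcal K$ contain the values of $U$ near $(t_0,y(t_0))$. Take $W$ from Lemma \ref{l:fan}, with the vertex of the cone moved to this point, and decrease $\tau$ so that $U\in\mathcal K$ in the cone. Then $Z(U)+W$ is an admissible subsolution on $(0,t_0+\tau)$ whose wild set is the cone. Theorem \ref{t:cond} gives infinitely many admissible weak solutions on this interval, and we extend them to $(0,T)$. \qed

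\subsection{Proof of Theorem \ref{t:jump}}

Let the jump be at $x=0$, with left and right limits $U_-$ and $U_+$. Let $U_R$ be the self-similar solution of the corresponding Riemann problem. By Proposition \ref{p:Riemann} its range $\mathcal K$ is compact in $\{\vr>0\}$, and it dissipates at a rate $D_0>0$ along a line $x=y(t)$.

For small $r$, let $V_\pm$ be the solution from Proposition \ref{p:GL} whose data equal $U^0$ for $0<\pm x<r$ and $U_\pm$ elsewhere. Then $\|V_\pm-U_\pm\|_\infty\to0$ as $r\to0$. By Lemma \ref{l:WS} there is $\sigma_0$, independent of small $r$, such that
\[
V_\pm=U_\pm\ \text{ for }\pm x<-\sigma_0t,\qquad U_R=U_\pm\ \text{ for }\pm x>\sigma_0t.
\]
Take $W$ and $\delta$ from Lemma \ref{l:fan} with $I=(0,\infty)$ and $\sigma>\sigma_0$. They do not depend on $r$. Put
\[
Z=Z(U_R)+\big(Z(V_+)-Z(U_+)\big)+\big(Z(V_-)-Z(U_-)\big)+W.
\]
This field solves the linear system \eqref{eq:linear}, since the source of $W$ is absorbed by the shock of $U_R$. It equals $Z(V_\pm)$ for $\pm x>\sigma t$, so its data agree with $U^0$ on $(-r,r)$. For small $r$ the sum of the two brackets is smaller than $\delta$. Hence $Z$ is an admissible subsolution on $(0,\tau)\times\R$ whose wild set is the cone.

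The solutions given by Theorem \ref{t:cond} have common bounds, and infinitely many of them are distinct in any neighborhood of the vertex. Lemma \ref{l:glue} turns them into global solutions on $\T$ with data $U^0$. \qed

\section{Proof of Theorem \ref{t:class}}\label{s:class}

\subsection{Solutions without entropy production}

The following lemma uses the entropy kernel of \cite{LPT}. The idea that the hypograph and the epigraph of a solution are transported along curves which cannot cross comes from the theory of Lagrangian representations, see for instance \cite{AMT}.

\begin{lemma}\label{l:Lip}
Let $U$ be a bounded weak solution in an open rectangle with $\sup w_-<\inf w_+$. Suppose that $U(t,\cdot)$ is continuous for almost every $t$, and that $U$ conserves every smooth entropy defined near the closure of its range. Then $U$ is locally Lipschitz.
\end{lemma}

\begin{proof}
For $\xi>\sup w_-$ put
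\[
n_\xi^+=(w_+-\xi)_+^\lambda(\xi-w_-)^\lambda,\qquad n_\xi^-=(\xi-w_+)_+^\lambda(\xi-w_-)^\lambda,\qquad s_\xi=\kappa\xi+(1-\kappa)u.
\]
The identities $u\pm c-s_\xi=\kappa(w_\pm-\xi)$ and $\lambda\kappa=\frac12(1-\kappa)$ show that $(n^\pm_\xi,s_\xi n^\pm_\xi)$ are entropy pairs. They become smooth after averaging in $\xi$, and they are continuous in $\xi$. Therefore
\begin{equation}\label{eq:kinetic}
\pt n_\xi^\pm+\px(s_\xi n_\xi^\pm)=0\qquad\text{for every such }\xi.
\end{equation}

We work near a compact subset of the rectangle. Fix $\tau>0$ so small that all curves with speeds $s_\xi$, $\xi\le\sup w_+$, which start there remain well inside the rectangle for a time $\tau$. Let $t_0$ be a Lebesgue point of $t\mapsto U(t,\cdot)\in L^1$ at which $U(t_0,\cdot)$ is continuous. Let $x_1<x_2$ and suppose that
\[
w_+(t_0,x_1)-w_+(t_0,x_2)=4a>0 .
\]
We claim that $a\le C(x_2-x_1)/\tau$. Shrinking the interval, we may assume that $w_+(t_0,\cdot)$ stays between its end values on $[x_1,x_2]$. Let $\xi$ be the mean of these values and put
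\[
n_1=n^+_{\xi+a},\quad n_2=n^-_{\xi-a},\quad n=n_\xi^++n_\xi^-,\qquad s_1=s_\xi+\kappa a,\quad s_2=s_\xi-\kappa a.
\]
Then $n_1n_2=0$, and $n\ge C^{-1}a^\lambda$ wherever $n_1$ or $n_2$ is positive.

By \eqref{eq:kinetic} there are Lipschitz functions $N_1,N_2,N$ with $\px N_i=n_i$, $\pt N_i=-s_in_i$ and $\px N=n$, $\pt N=-s_\xi n$. Choose intervals $I_i\subset[x_1,x_2]$, with $I_1$ to the left of $I_2$, such that $n_i(t_0,\cdot)>0$ on $I_i$. Let $A_i$ be the composition of $N_i$ with a non-decreasing piecewise affine function, chosen so that $A_i(t_0,\cdot)$ rises from $0$ to $1$ across $I_i$. For $t_0\le t\le t_0+\tau$ the functions $g_i=\px A_i$ are compactly supported probability densities. They vanish where $n_i=0$ and satisfy $\pt A_i=-s_ig_i$. Thus, for every Lipschitz $h$,
\[
\frac{{\rm d}}{{\rm d}t}\int hg_i\dx=\int(\pt h+s_i\px h)\,g_i\dx .
\]
For $h=A_1$ and $i=2$ the right-hand side is $\int(s_2-s_1)g_1g_2\dx=0$. So $\int A_1g_2\dx=1$ at all these times, which means that the mass $g_1$ stays to the left of the mass $g_2$. As $N$ is non-decreasing in $x$, it follows that
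\[
Y(t):=\int N\,(g_2-g_1)\dx\ge0 .
\]
On the other hand $Y(t_0)\le Ca^\lambda(x_2-x_1)$ and
\[
Y'=-\kappa a\int n\,(g_1+g_2)\dx\le-C^{-1}a^{1+\lambda}.
\]
This proves the claim, and so $\px w_+$ is locally bounded below. The hypotheses are invariant under $(t,x)\mapsto(-t,-x)$, which gives the upper bound, and under $(x,u)\mapsto(-x,-u)$, which gives the bounds for $w_-$. The time derivatives are then bounded by \eqref{eq:euler}.
\end{proof}

We shall use the following facts about a solution in $BV_{\rm loc}$ with density bounded below, see \cite{AFP,Dafbook}. Its jump set is covered by countably many $C^1$ curves. At almost every jump point the Rankine--Hugoniot conditions hold with a finite speed, and the energy dissipation is non-zero because $p(v)$ is strictly convex. Hence there are two possibilities.
\begin{itemize}
\item[(A)] The jump set has positive length. Then $\mu(\Gamma)>0$ for some Lipschitz graph $\Gamma$, and Theorem \ref{t:shock} applies.
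\item[(B)] The jump set has zero length. Then $U(t,\cdot)$ is continuous for almost every $t$, and all smooth entropies are conserved by Vol'pert's chain rule.
\end{itemize}

\subsection{Regularity for a short time}

\begin{lemma}\label{l:short}
Suppose that $U^0$ has small local oscillation and only finitely many admissible weak solutions on $(0,T)$. Then each of them is classical on some interval $(0,\tau)$, with $\px w_\pm\ge-C$ there.
\end{lemma}

\begin{proof}
Let $U$ be one of the solutions and let $x_0\in\T$. Choose an interval around $x_0$ on which $U^0$ is $\delta_\gamma$-close to a constant state, and extend $U^0$ from this interval to $\R$ by that constant. Let $V$ be the solution given by Proposition \ref{p:GL}. By Lemma \ref{l:glue} some admissible weak solution with data $U^0$ equals $V$ on a rectangle $(0,\tau')\times(x_0-r',x_0+r')$, and we may take $\tau'<T$.

Case (A) cannot occur in this rectangle, since it would give infinitely many solutions. So we are in case (B), and $V$ is locally Lipschitz there by Lemma \ref{l:Lip}. By \eqref{eq:bounds} it satisfies $\px w_\pm\ge-C$ on a smaller rectangle of the same form. Lemma \ref{l:WS} gives $U=V$ on a still smaller one. Finitely many such rectangles cover $(0,\tau)\times\T$ for some $\tau>0$.
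\end{proof}

\subsection{Proof of parts (i) and (ii)}

By \eqref{eq:bounds}, a classical solution on $(0,T)$ satisfies $\px w_\pm\ge-C$ on $(0,T')$ for every $T'<T$. Part (i) therefore follows from Lemma \ref{l:WS} and Proposition \ref{p:LPS}.

Let $T>T_*$ and suppose that there are only finitely many admissible weak solutions on $(0,T)$. Let $U$ be one of them. By Lemma \ref{l:short} we have $T_*>0$, and by part (i) $U$ is classical on $(0,T_*)$. By \eqref{eq:density} the density is bounded below up to $T_*$, and $\px w_\pm\le C$ on $(T_*/2,T_*)$. Hence $U(t)$ converges in $L^1$ as $t\uparrow T_*$, and the Riemann invariants of the limit $U(T_*)$ satisfy the same bound. They have one-sided limits everywhere and can only jump downwards.

By concatenation, the data $U(T_*)$ have only finitely many admissible weak solutions on $(T_*,T)$. The restriction of $U$ is one of them, because the convergence from the left is strong. Theorem \ref{t:jump} shows that $U(T_*)$ has no jumps, so it is continuous. By Lemma \ref{l:short}, $U$ is classical on some interval $(T_*,T_*+\tau)$, with $\px w_\pm\ge-C$.

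Monotone functions which converge in $L^1$ to a continuous limit converge locally uniformly. The two one-sided bounds thus imply that $U$ is continuous across $t=T_*$. Being locally Lipschitz on both sides, it conserves all smooth entropies. Lemma \ref{l:Lip} applies near each point of $\{T_*\}\times\T$ and shows that $U$ is classical on $(0,T_*+\tau)$. This contradicts the definition of $T_*$ and proves (ii).

\subsection{Proof of part (iii)}

If $T_*>0$, the lower bound in \eqref{eq:bounds} passes to the data as $t\to0$.

Conversely, let $\px w_\pm^0\ge-C$. Mollify $w_\pm^0$ and consider the corresponding smooth solutions. Near each point $\inf w_+^0-\sup w_-^0$ is bounded below, and the invariants are transported with bounded speed. So, as long as the solutions exist and for a time independent of the mollification, $c$ is bounded above and below. By \eqref{eq:Riccati} and \eqref{eq:bounds} they exist on a common interval, where $-C'\le\px w_\pm\le C'/t$. A subsequence converges to a classical solution with data $U^0$.

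Finally, let $T_*=\infty$. By \eqref{eq:density} the integral $\int^\infty c^\lambda\dt$ diverges along every characteristic. Then \eqref{eq:bounds} gives $\px w_\pm\ge0$. By periodicity the solution, and hence $U^0$, is constant. Constant data clearly have $T_*=\infty$. \qed

\subsection{Proof of Corollary \ref{c:BV}}

If $U$ is locally Lipschitz, it is unique by \eqref{eq:bounds} and Lemma \ref{l:WS}. Suppose now that its data have only finitely many admissible weak solutions on $(0,T)$. Then $U(t_0,\cdot)$ is continuous for almost every $t_0$, either by assumption or because case (A) is excluded. For almost every such $t_0$, the restriction of $U$ to $(t_0,T)$ is an admissible weak solution with data $U(t_0,\cdot)$. By concatenation these data have only finitely many solutions on $(t_0,T)$. Theorem \ref{t:class} shows that $U$ is classical on $(t_0,T)$, and we let $t_0\to0$. \qed

\end{document}
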